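# Büchi Arithmetic Is Decidable Only on Pisot Bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Büchi arithmetic extends Presburger arithmetic with access to the digits of numbers. It is decidable when the base is an integer or, more generally, a Pisot number, because finite automata can then perform addition. We prove the converse.

For a real base $\beta>1$, Büchi arithmetic is decidable if and only if $\beta$ is a Pisot number. Over the natural numbers we obtain a dichotomy: either addition is recognized by a finite automaton, or multiplication is definable. It holds for all linear numeration systems with a dominant root, and for all numeration systems on a regular language of exponential growth. We then show that every non-periodic, uniformly recurrent morphic word $w$ defines a numeration system of its own. Consequently, $(\mathbb N;+,w)$ has a decidable theory exactly when $w$ is automatic in a system with recognizable addition. For example, the fixed point of $a\mapsto abbb$, $b\mapsto a$ defines multiplication.

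Over the natural numbers, the dividing line is whether appending zeros to a representation multiplies its value by a constant, up to a bounded error.

## 1 Introduction

Finite automata can add integers written in base $k$. By the Büchi–Bruyère theorem [Bü60, BHMV94], the relations they recognize are those definable in $(\mathbb N;+,V_k)$, and this structure has a decidable theory. This paper determines for which other bases decidability survives.

A *linear numeration system* is a strictly increasing sequence of integers $U=(U_n)$, with $U_0=1$, that satisfies a linear recurrence. It has *dominant root* $\beta$ if $U_{n+1}/U_n\to\beta>1$. Every $x\in\mathbb N$ has a greedy expansion $x=\sum x_iU_i$. For $x\ge1$, let $V_U(x)$ be the least $U_i$ with $x_i\ne0$, and set $V_U(0)=0$. A *Pisot number* is a real algebraic integer greater than $1$ whose other conjugates all have modulus less than $1$.

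**Theorem 1.1 (Bruyère and Hansel [BH97]).** *Suppose the characteristic polynomial of the recurrence of $U$ is the minimal polynomial of a Pisot number. Then a relation is definable in $(\mathbb N;+,V_U)$ if and only if a finite automaton recognizes its greedy expansions. In particular, the theory of $(\mathbb N;+,V_U)$ is decidable.*

**Example 1.2.** Appending a zero to an expansion replaces each $U_i$ by $U_{i+1}$. The table shows how far this is from multiplication by $\beta$.

| System | $\beta$ | $U_{n+1}-\beta U_n$ |
|---|---|---|
| $1,2,3,5,8,\dots$ (Fibonacci) | $(1+\sqrt5)/2$ | $0.38,\ -0.24,\ 0.15,\ -0.09,\dots$ |
| $1,3,7,15,31,\dots$ (skew binary) | $2$ | $1,\ 1,\ 1,\ 1,\dots$ |
| $1,4,7,19,40,\dots$ ($U_{n+2}=U_{n+1}+3U_n$) | $(1+\sqrt{13})/2$ | $1.70,\ -2.21,\ 2.88,\ -3.75,\dots$ |

In the first system the errors are summable, and Theorem 1.1 applies. In the other two they accumulate. We will see that both of them define multiplication. ◁

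### 1.1 Decidable bases and their applications

Theorem 1.1 has counterparts for real numbers in a Pisot base [CLR15], and for numeration systems on regular languages that satisfy a Pisot condition [LR01, CCDO25]. These results drive the prover Walnut [Sha22]. To decide a first-order property of an infinite word $w$, one finds a numeration system in which automata recognize both $w$ and addition. This works for the Thue–Morse, Fibonacci and Tribonacci words, among many others.

Some infinite families of bases can be handled at once. Hieronymi et al. [HM+24] do so for the Ostrowski systems. Kaszycki, Mansutti and Starchak [KMS26] do so for all integer bases $t$. They also show that their parametric theory becomes undecidable once the digit shift $x\mapsto t\cdot x$ is added. Their work is our starting point: we ask which bases can belong to a decidable family at all, and the shift again turns out to be decisive.

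### 1.2 What is known about the other bases

Outside the Pisot case, the automata constructions are known to break down. Berend and Frougny [BF94] prove that normalization in a real base is computable by finite automata, over all digit alphabets, only if the base is Pisot. Frougny and Solomyak [FS96] prove the analogue for linear systems given by the minimal polynomial of a Perron number. These are the closest earlier results. They exclude one decision procedure, but do not show that the theory is undecidable.

The standard undecidability results combine two independent bases [Vil92, Bès97, HS22]; see [KNO26] for recent work in this direction. For a single morphic word $w$, the monadic second-order theory of $(\mathbb N;<,w)$ is always decidable [CT02]. The first-order theory of $(\mathbb N;+,w)$ can be undecidable, since the characteristic word of the squares is morphic [Put57]. That word is not recurrent. To our knowledge, it was open whether the fixed point of a primitive substitution always has a decidable theory.

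### 1.3 Our contributions

For real $\beta>1$, let $X_\beta(x,u,d)$ hold when $u=\beta^i$ for some $i\in\mathbb Z$ and $d$ is the digit of weight $u$ in the greedy $\beta$-expansion of $x$.

**Theorem 1.3 (Real bases).** *The theory of $(\mathbb R_{\ge0};1,+,\le,X_\beta)$ is decidable if and only if $\beta$ is a Pisot number.*

Over the natural numbers, the failure of decidability is as strong as possible.

**Theorem 1.4 (Linear systems).** *Let $U$ be a linear numeration system with dominant root $\beta$. If $\beta$ is a Pisot number and $U$ ultimately satisfies the recurrence given by its minimal polynomial, then the theory of $(\mathbb N;+,V_U)$ is decidable. Otherwise, multiplication is definable in $(\mathbb N;+,V_U)$.*

For instance, take $s,t\ge1$ and let $U_0=1$, $U_1=t+1$, $U_{n+2}=tU_{n+1}+sU_n$. The theory is decidable exactly when $s\le t+1$. So no decision procedure can treat both coefficients as free parameters.

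A *regular numeration system* $S$ represents $x\in\mathbb N$ by the word of rank $x$ in an infinite regular language [LR01]. Its *Büchi arithmetic* is the theory of $(\mathbb N;+)$ expanded with all $S$-recognizable relations, each given by an automaton.

**Theorem 1.5 (Regular systems).** *Let $S$ be a regular numeration system with growth rate $\beta>1$. Exactly one of the following holds, and one can decide which.*

1. *Addition is $S$-recognizable, and the Büchi arithmetic of $S$ is decidable. In this case some power of $\beta$ is a Pisot number.*
2. *Multiplication is definable in the Büchi arithmetic of $S$.*

The growth assumption is needed. The unary system gives Presburger arithmetic, which is decidable although unary addition is not recognizable.

Our last theorem concerns a single word, with no numeration system supplied. It shows that, on uniformly recurrent morphic words, the method behind Walnut covers every case in which a decision procedure exists.

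**Theorem 1.6 (Morphic words).** *Let $w$ be a uniformly recurrent morphic word. Exactly one of the following holds.*

1. *The word $w$ is automatic in a regular numeration system with recognizable addition, and the theory of $(\mathbb N;+,w)$ is decidable.*
2. *Multiplication is definable in $(\mathbb N;+,w)$.*

*The second case holds whenever $w$ is a non-periodic coding of a fixed point of a primitive substitution whose Perron eigenvalue is not a Pisot number.*

The proofs share one idea. Digits let us quantify over finite sets of positions. If the shift is not almost linear, its error grows without bound, but more slowly than the numbers themselves. Comparing the two sizes links distant positions, and Section 3 turns such a link into arithmetic. Section 4 proves the dichotomy in an abstract form. Section 5 applies it to numeration systems, and Section 6 to words.

## 2 Preliminaries

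We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$ for large arguments.

### 2.1 Positions and words

*Definable* means first-order definable without parameters. WS1S is the structure whose elements are the natural numbers, called *positions*, and the finite sets of positions, with order and membership.

Words $v=v_{n-1}\dots v_0$ over a finite alphabet are indexed from the right. A word is coded in WS1S by its length and a tuple of finite sets. When a structure interprets WS1S, we treat positions and words as additional sorts of that structure.

A relation on words is *automatic* if a finite automaton accepts its tuples, padded on the left with $\#$ to a common length and read synchronously.

**Fact 2.1 ([Bü60, BHMV94]).** *The automatic relations are those definable in WS1S. They are effectively closed under first-order definitions. Hence a structure presented by automatic relations has a decidable theory.*

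### 2.2 Recurrences and rational series

A linear recurrence sequence (LRS) $y$ is ultimately equal to $\sum_jP_j(n)\eta_j^n$, with distinct $\eta_j\neq0$ and non-zero polynomials $P_j$. We call $\eta_j$ a *root* of *multiplicity* $m_j=\deg P_j+1$, and $\prod_j(X-\eta_j)^{m_j}$ the *minimal polynomial* of $y$.

For a polynomial $R=\sum R_jX^j$, we write $R\cdot y$ for the sequence $n\mapsto\sum R_jy_{n+j}$. This operation lowers the multiplicity of each root by its multiplicity in $R$. The next fact is standard; see [BR11].

**Fact 2.2.** *Let $y$ have a minimal polynomial of degree $d\ge1$. Let $r$ be the largest modulus of a root, and $k+1$ the largest multiplicity of a root of modulus $r$. Then $\max_{j<d}|y_{n+j}|\asymp n^kr^n$. If $y$ is integer-valued, its minimal polynomial lies in $\mathbb Z[X]$.*

**Lemma 2.3.** *Let $y$ be an integer LRS that is not ultimately zero. If $y_{n+1}-\rho y_n\to0$ for some real $\rho>1$, then $\rho$ is a Pisot number and has the same minimal polynomial as $y$.*

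*Proof.* Apply Fact 2.2 to $(X-\rho)\cdot y$. All roots of $y$ lie in the open unit disc, except possibly for a simple root $\rho$. Each monic irreducible factor of the minimal polynomial of $y$ has a non-zero integer constant term, so it has a root outside that disc. Hence there is exactly one such factor, and it vanishes at $\rho$. ∎

A map $f:\Sigma^*\to\mathbb R$ is a *rational series* if $f(v)=\mathbf l\,\mu(v)\,\mathbf r$ for vectors $\mathbf l,\mathbf r$ and a morphism $\mu$ into real square matrices.

**Lemma 2.4.** *Let $f$ be a rational series, and let $M(n)=\max(1,\max_{|v|\le n}|f(v)|)$. There is a constant $C$ such that $M(n+e)\le C\,M(n)M(e)$ for all $n,e\in\mathbb N$.*

*Proof.* The matrix $(f(vu))_{v,u}$ has finite rank $d$, and we may assume $d\ge1$. Choose rows $r_1,\dots,r_d$ and columns $s_1,\dots,s_d$ that give an invertible submatrix, with inverse $(c_{ij})$. Let $k$ bound the lengths of these words. For all $v,u$,
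$$f(vu)=\sum_{i,j}f(vs_i)\,c_{ij}\,f(r_ju).$$
Taking $|v|=k+1$ gives $M(n+1)=O(M(n))$. For arbitrary $v$ and $u$, the identity then gives
$$M(n+e)=O\big(M(n+k)M(e+k)\big)=O\big(M(n)M(e)\big).\qquad∎$$

### 2.3 Regular numeration systems

Let $L$ be an infinite regular language over an ordered alphabet $\Sigma$ with least letter $0$. The *radix order* compares words first by length and then lexicographically. The system $S$ on $L$ represents $x$ by the word of $L$ that has exactly $x$ predecessors in $L$.

A relation on $\mathbb N$ is *$S$-recognizable* if its representations form an automatic relation. The *growth rate* of $S$ is the spectral radius of the adjacency matrix of the trim minimal automaton of $L$. An infinite word is *$S$-automatic* if, for each letter, the set of its occurrences is $S$-recognizable.

## 3 From positions to arithmetic

### 3.1 Orbits of an increasing map

Part (1) of the next lemma follows Elgot and Rabin [ER66] and Thomas [Tho75]. Villemaire [Vil92] used the same device for two bases. Part (2) is what lets us define multiplication on the original domain.

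**Lemma 3.1.** *Suppose a structure interprets WS1S and defines a strictly increasing map $F$ on positions, with $F(n)-n$ unbounded.*

1. *The structure interprets $(\mathbb N;+,\times)$.*
2. *If $F(n)-n\ge\eta\log n$ for some $\eta>0$ and all large $n$, then every computable relation on words is definable.*

*Both statements also hold when $F$ maps an arithmetic progression of positions to itself.*

*Proof.* Call a position a *source* if it is not in the image of $F$. Exactly $F(n)-n$ sources are at most $F(n)$, so there are infinitely many sources $s_0<s_1<\cdots$. Their forward orbits under $F$ are infinite and pairwise disjoint.

Orbits are definable. A position $a$ lies on the orbit of $s$ if and only if it belongs to every finite set that contains $s$ and contains $F(b)$ whenever it contains some $b<a$.

(1) Take a finite set of positions lying on these orbits. List it in increasing order and replace each element by its source. This gives a finite sequence of sources, and every such sequence arises because the orbits are infinite. Grouping the sequence into consecutive triples, we can quantify over finite ternary relations on the sources. The recursive definitions of addition and multiplication then become first-order. This gives a copy of $(\mathbb N;+,\times)$ in which $s_i$ stands for $i$.

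(2) Fix $n_0\ge2$ from which the inequality holds, and let $n_{j+1}=F(n_j)$. The set of all $n_j$ is definable. Call the interval $(n_j,n_{j+1}]$ *row $j$*, and let $w_j=F(n_j)-n_j$ be its size. Row $j$ meets the orbit of each of $s_0,\dots,s_{w_j-1}$ exactly once. Since $w_j\ge\eta\log(j+2)$, there is an integer $k$ such that $j<k^{w_j}$ for all $j$.

Label the positions in rows $0,\dots,J$ with digits from $\{0,\dots,k-1\}$. Such a labelling is a tuple of finite sets. It assigns a number to each row: the digit of weight $k^i$ is the label on the orbit of $s_i$. This number is definable as an element of the copy of arithmetic from (1).

There is exactly one labelling in which row $0$ holds $0$ and each later row holds the successor of the previous one. So the map that sends a position in row $j$ to $s_j$ is definable. A position above $n_0$ is determined by its row and its source. Using a pairing function, we obtain a definable injection of all positions into the sources.

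We can therefore quantify over finite relations on positions, and define addition and multiplication of positions. A word can then be identified with a position through its digits, and every computable relation is definable in $(\mathbb N;+,\times)$.

Finally, an arithmetic progression and its finite subsets form another copy of WS1S. Every position is determined by an element of the progression and a bounded offset. This gives the last statement. ∎

### 3.2 Real bases

We use the following theorem of Feng.

**Fact 3.2 ([Fen16]).** *If $\beta>1$ is not a Pisot number and $H\ge\beta$ is an integer, then the finite sums $\sum_{i\ge0}a_i\beta^i$ with $a_i\in\{-H,\dots,H\}$ are dense in $\mathbb R$.*

*Proof of Theorem 1.3.* For Pisot $\beta$, decidability follows from the effective translation into Büchi automata in [CLR15]. Suppose $\beta$ is not Pisot.

Represent position $n$ by $\beta^n$. Choose $c$ with $1/(1-\beta^{-c})<\beta$. If a finite set $X\subseteq\mathbb N$ lies in one residue class modulo $c$, then $\sum_{i\in X}\beta^i$ is a greedy expansion. So $c$-tuples of reals code all finite sets of positions, and the structure interprets WS1S.

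Fix an integer $H\ge\beta$. The map $\nu(v)=\sum v_i\beta^i$ on words over $\{0,\dots,H\}$ is definable: split the positions of $v$ by digit and by residue class, and add the resulting greedy expansions.

Let $F(n)$ be the least $m$ for which two words $u,v$ of length $m$, both ending in $n$ zeros, satisfy $0<|\nu(u)-\nu(v)|\le1$. This map is definable. We have $F(n)=n+h(n)$, where $h(n)$ is the least length of two words whose values differ by a non-zero amount of at most $\beta^{-n}$.

The number $h(n)$ exists by Fact 3.2. The map $h$ is non-decreasing. It is unbounded, since there are finitely many words of each length. By Lemma 3.1(1), the theory is undecidable. ∎

## 4 The shift dichotomy

Over the integers, appending a zero is no longer an exact multiplication. We isolate the properties of a numeration system that our argument needs.

**Definition 4.1.** A *value map* consists of a finite alphabet $\Sigma\ni0$, a map $\nu:\Sigma^*\to\mathbb N$, a non-decreasing integer LRS $B$, and an integer $p\ge1$. We require that there be $\beta>1$ and $\kappa\in\mathbb N$ such that the following hold, where $\rho=\beta^p$ and $T(n)=(n+1)^\kappa\beta^n$.

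- **(V1)** The map $\nu$ is a rational series, and $\nu(v)=O(T(|v|))$.
- **(V2)** We have $B(n)\asymp T(n)$ and $B(n+p)/B(n)\to\rho$. Every $x<B(n)$ equals $\nu(v)$ for some $v$ of length at most $n$.
- **(V3)** There is a deterministic finite automaton such that $\nu(vs)-\nu(v0^{|s|})$ depends only on $s$ and on the state reached on $v$. This difference is $O(T(|s|))$.
- **(V4)** The *shift error* $E(v)=\nu(v0^p)-\rho\,\nu(v)$ satisfies $\max_{|v|=n}|E(v)|=o(T(n))$.

**Theorem 4.2.** *Consider a value map.*

1. *If $E$ is bounded, then the relation $\nu(u)+\nu(v)=\nu(w)$ is automatic.*
2. *If $E$ is unbounded, then multiplication is definable in every expansion of $(\mathbb N;+)$ that interprets WS1S and defines $\nu$ and $B$.*

### 4.1 Bounded error

*Proof of Theorem 4.2(1).* For $|s|=p$, property (V3) gives $\nu(vs)\le\rho\,\nu(v)+O(1)$. Hence $\nu(v)=O(\beta^{|v|})$, and $\kappa=0$ by (V2).

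We show that the language of padded solutions has finitely many Myhill–Nerode classes. Let $t=(t_1,t_2,t_3)$ be a well-formed prefix of a padded triple. If $t_i\in\#^*$, call $t_i$ *blank* and put $F_i(n)=0$. Otherwise put $F_i(n)=\nu(v_i0^n)$, where $v_i$ is $t_i$ without its padding. Let $G_t=F_1+F_2-F_3$.

Consider a continuation $s$ of length $n$. By (V1) and (V3), $ts$ is a solution exactly when it is well-formed and $G_t(n)$ equals a certain integer. That integer has absolute value at most $C_0\beta^n$, for a constant $C_0$. It depends only on $s$, on which $t_i$ are blank, and on the states reached on the other $t_i$.

Call a residue $j\in\{0,\dots,p-1\}$ *live* for $t$ if $|G_t(n)|\le C_0\beta^n$ for some $n\equiv j \pmod p$. Accepted continuations have lengths in live residues only. Since $E$ is bounded,
$$\left|\frac{G_t(n+p)}{\beta^{n+p}}-\frac{G_t(n)}{\beta^n}\right|\le\frac{3\sup|E|}{\beta^{n+p}}.$$
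The right-hand side is summable. So, for live $j$, we have $|G_t(n)|\le C_1\beta^n$ for *all* $n\equiv j\pmod p$, with $C_1$ independent of $t$.

Write $\nu(v)=\mathbf l\,\mu(v)\,\mathbf r$. The integer sequence $i\mapsto G_t(j+pi)$ satisfies the recurrence given by the characteristic polynomial of $\mu(0)^p$. It is therefore determined by a fixed number of initial terms, and for live $j$ these terms are bounded. So only finitely many such sequences occur.

The class of $t$ is determined by its blanks, its states, its live residues and these sequences. ∎

### 4.2 Unbounded error

To prove Theorem 4.2(2), it suffices to define a map $F$ as in Lemma 3.1(2). Indeed, the relation $\nu(u)\nu(v)=\nu(w)$ on words is computable, since $\nu$ is an integer-valued rational series. As $\nu$ is onto $\mathbb N$, this relation defines multiplication. We distinguish two cases.

**Lemma 4.3.** *If $\kappa\ge1$, a map $F$ as in Lemma 3.1(2) is definable.*

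*Proof.* Let $y_i=B(pi)$, and let $P$ be the minimal polynomial of $y$. We have $y_i\asymp i^\kappa\rho^i$ and $(X-\rho)\cdot y=o(i^\kappa\rho^i)$. By Fact 2.2, $\rho$ is a root of multiplicity $\kappa+1$, no root has larger modulus, and every other root of modulus $\rho$ has smaller multiplicity.

The conjugates of $\rho$ also have multiplicity $\kappa+1$, because $P\in\mathbb Z[X]$. So the other conjugates have modulus less than $\rho$. Let $Q$ be the minimal polynomial of $\rho$. Since $Q^2$ divides $P$, we can set
$$y'=(P/Q^2)\cdot y,\qquad z=Q\cdot y'.$$
These are integer combinations of shifts of $y$, so they are definable. Their minimal polynomials are $Q^2$ and $Q$. Hence there are $a,a''>0$, a real $a'$ and $\rho_1<\rho$ such that, for large $i$,
$$|y'_i|=(ai+a')\rho^i+O(\rho_1^i),\qquad |z_i|=a''\rho^i+O(\rho_1^i).$$

For large $m$, let $F(m)$ be the least $i$ with $|z_i|\ge|y'_m|$. Then $F(m)=m+\log_\rho m+O(1)$.

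It remains to check that $F$ is ultimately strictly increasing. Put $i=F(m)$, so that $|z_{i-1}|<|y'_m|$. The ratio $|z_i/z_{i-1}|$ is exponentially close to $\rho$, whereas $|y'_{m+1}/y'_m|=\rho(1+1/m+O(m^{-2}))$. So $|z_i|<|y'_{m+1}|$ for large $m$. As $|z|$ is ultimately increasing, $F(m+1)>i$.

The index $m$ stands for the position $pm$, so $F$ acts on an arithmetic progression of positions. ∎

**Lemma 4.4.** *If $\kappa=0$ and $E$ is unbounded, a map $F$ as in Lemma 3.1(2) is definable.*

*Proof.* The shift error is a rational series. Let $M(n)=\max(1,\max_{|v|\le n}|E(v)|)$. Then $M(n)\to\infty$, and $M(n)=o(\beta^n)$ by (V4).

With $C$ from Lemma 2.4, choose $e_0\geq1$ such that $C\,M(e_0)<\beta^{e_0}$. Iterating that lemma gives $\beta_1\in(1,\beta)$ and a constant $C_1$ such that
$$M(n+e)\le C_1\beta_1^{\,e}M(n)\qquad\text{for all }n,e.\tag{1}$$

The definition of $E$ involves $\rho$, which may be irrational, so $M$ need not be definable. We approximate it by comparing the shifts of $x$ and of a multiple of $x$, as in Hyers's theorem on almost additive maps [Hye41].

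Choose $C_2$ with $\nu(v)\le C_2\beta^{|v|}$ for all $v$, and $B(n)\ge\beta^n/C_2$ for large $n$. Fix a large $e$, and let $b=\lfloor\beta^e/(2C_2^2)\rfloor$. Since $\beta_1<\beta$, we can take $e$ so large that
$$M(n+e)\le\tfrac b2M(n)\quad\text{for all }n,\qquad b\,\nu(v)<B(n+e)\quad\text{whenever }|v|\le n.$$
By (V2), for every $v$ with $|v|\le n$ there is $v'$ with $|v'|\le n+e$ and $\nu(v')=b\,\nu(v)$. Define
$$A(n)=\max\big\{\,|b\,\nu(v0^p)-\nu(v'0^p)|\ :\ |v|\le n,\ |v'|\le n+e,\ \nu(v')=b\,\nu(v)\,\big\}.$$
This map is definable and non-decreasing. The terms containing $\rho$ cancel, so
$$b\,\nu(v0^p)-\nu(v'0^p)=b\,E(v)-E(v').$$
Therefore $\frac b2M(n)\le A(n)\le\frac{3b}2M(n)$ for large $n$. In particular $A$ is unbounded, and for large $n$ it satisfies (1) with $3C_1$ in place of $C_1$.

Let $f(m)$ be the least $n$ with $A(n)\ge B(m)$. Since $A(n)=O(\beta_1^n)$, there is $\eta>0$ such that $f(m)\ge(1+\eta)m$ for large $m$.

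Next, $A(f(m)-1)<B(m)$. So, for large $m$ and every $c$,
$$A(f(m)+c)\le 3C_1\beta_1^{\,c+1}B(m).$$
As $B(n)\asymp\beta^n$, we can fix $c$ such that the right-hand side is less than $B(m+c)$ for all large $m$. Then $f(m+c)>f(m)+c$.

Hence $F(m)=c\lceil f(m)/c\rceil$ is strictly increasing on the large multiples of $c$, and $F(m)-m\ge\eta m$. ∎

This completes the proof of Theorem 4.2.

## 5 Numeration systems

### 5.1 Linear systems

*Proof of Theorem 1.4.* Let $\Sigma=\{0,\dots,H\}$ contain all greedy digits. Put $\nu(v)=\sum v_iU_i$, $B=U$ and $p=1$.

*These data form a value map.* Fact 2.2 gives $U_n\asymp n^\kappa\beta^n$ for some $\kappa$. Let $d$ be the order of the recurrence. Appending a letter to $v$ updates the vector $(\nu(v),\nu(v0),\dots,\nu(v0^{d-1}),1)$ linearly, which gives (V1). Greedy expansions give (V2). For (V3), note that $\nu(vs)-\nu(v0^{|s|})=\nu(s)$. Finally,
$$E(v)=\sum_iv_i\varepsilon_i,\qquad\text{where }\varepsilon_i=U_{i+1}-\beta U_i=o(U_i),$$
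which gives (V4).

By this formula, $E$ is bounded if and only if $\sum|\varepsilon_i|<\infty$. By Lemma 2.3, this implies the Pisot condition in the statement. Conversely, that condition makes $\varepsilon_i$ decay exponentially.

*Suppose $E$ is bounded.* By Theorem 4.2(1), addition and equality of values are automatic. The greedy expansion of $x$ is the radix-greatest word of value $x$ without a leading zero. So the greedy expansions form a regular language, on which $+$ and $V_U$ are automatic. By Fact 2.1, the theory is decidable.

*Suppose $E$ is unbounded.* Represent position $i$ by $U_i$. Greedy expansions respect the order of the integers. Hence erasing the digits of $x$ below position $i$ yields the largest $y\le x$ such that $y=0$ or $V_U(y)\ge U_i$. Differences of consecutive truncations then define the digits of $x$.

There is $\delta>0$ with $U_{i+1}\ge(1+\delta)U_i$ for all $i$. So, for $c$ large enough, $\sum_{i\in X}U_i$ is a greedy expansion whenever $X$ lies in one residue class modulo $c$. As in Section 3.2, the structure interprets WS1S and defines $\nu$. It also defines $B$, and Theorem 4.2(2) applies. ∎

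### 5.2 Regular systems

Let $S$ be the system on $L$, with growth rate $\beta>1$. For *every* word $v\in\Sigma^*$, let $\nu(v)$ be the number of words of $L$ that precede $v$ in radix order. On $L$, this is the number represented by $v$. Let $B(n)=\nu(0^n)$, the number of words of $L$ shorter than $n$.

By the Perron–Frobenius theorem, each eigenvalue of modulus $\beta$ of the adjacency matrix is $\beta$ times a root of unity. Choose $p$ so that all these eigenvalues have $p$-th power $\rho=\beta^p$.

**Lemma 5.1.** *These data form a value map. The Büchi arithmetic of $S$ interprets WS1S and defines $\nu$ and $B$.*

*Proof.* Take the minimal complete automaton of $L$, and let $N_q(n)$ count the words of length $n$ accepted from state $q$. The sequences $N_q$ and $B$ are LRS whose roots are eigenvalues of the adjacency matrix, or $1$. For a suitable constant $k$, each $N_q(n)$ and each entry of the $n$-th power of that matrix is at most $B(n+k)$. Fact 2.2 thus gives $B(n)\asymp T(n)$ for some $\kappa$, and $N_q(n)=O(T(n))$.

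By the choice of $p$, applying $X^p-\rho$ lowers the multiplicity of every root of modulus $\beta$. So
$$B(n+p)-\rho B(n)=o(T(n)),\qquad N_q(n+p)-\rho N_q(n)=o(T(n)).$$
Property (V2) follows.

The value $\nu(v)$ counts the accepting runs of an automaton that guesses a smaller word of $L$, padded to length $|v|$. So $\nu$ is a rational series, and $\nu(v)\le B(|v|+1)$. This is (V1).

The difference in (V3) counts the words $s'<s$ of length $|s|$ with $vs'\in L$. It depends only on $s$ and on the state $q$ reached on $v$, and is at most $N_q(|s|)$.

For (V4), let $v=v_{n-1}\dots v_0$, and let $q_i$ be the state reached on $v_{n-1}\dots v_{i+1}$. Then
$$\nu(v)=B(n)+\sum_{i<n}\ \sum_{a<v_i}N_{q_i\cdot a}(i).\tag{2}$$
Appending $0^p$ increases each argument in (2) by $p$ and adds no term. The estimates above give (V4).

Since $\beta>1$, there are words $\alpha$, $\zeta$ and $z_0<z_1$ such that $|z_0|=|z_1|=h$, both $z_0$ and $z_1$ loop on the state reached on $\alpha$, and $\alpha\zeta\in L$. A bit string $b_m\dots b_0$ is coded by the number with representation $\alpha z_{b_m}\dots z_{b_0}\zeta$. An arbitrary word, cut into blocks of $h$ letters, is coded by a fixed number of bit strings.

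The relation between a word and the representations of its codes is automatic. Hence every automatic relation among words and representations pulls back to an $S$-recognizable relation. This interprets WS1S. It also defines $\nu$, because $\nu(v)$ is the number represented by the least word of $L$ that is not smaller than $v$. ∎

By Theorem 4.2, case (1) of Theorem 1.5 holds when $E$ is bounded, and case (2) holds otherwise. The two cases exclude each other. The next lemma gives the remaining claims. Let $Q=\sum Q_jX^j$ be the minimal polynomial of $\rho$, and set $E_Q(v)=\sum_jQ_j\,\nu(v0^{pj})$.

**Lemma 5.2.** *The shift error is bounded if and only if $\rho$ is a Pisot number and $E_Q$ takes finitely many values.*

*Proof.* Write $Q=(X-\rho)R$ with $R=\sum R_jX^j$. Then $E_Q(v)=\sum_jR_jE(v0^{pj})$.

Suppose $E$ is bounded. Then the integer-valued series $E_Q$ takes finitely many values. Take $\alpha,z_0,z_1,\zeta$ as above. Replacing $z_0,z_1$ by powers, we may assume that $p$ divides $h$. Put $k=|\zeta|$ and
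$$y_i=\nu(\alpha z_10^{hi+k})-\nu(\alpha z_00^{hi+k}).$$
This is an integer LRS. Moreover $y_i\ge1$, because it counts the word $\alpha z_0^{i+1}\zeta$. By (2), for $j\in\{0,1\}$,
$$\nu(\alpha z_{b_m}\dots z_{b_0}0^{hj+k})-\nu(\alpha z_0^{m+1}0^{hj+k})=\sum_{i\le m}b_i\,y_{i+j}.$$
Since $\nu(v0^h)-\beta^h\nu(v)$ is bounded, so are the sums $\sum b_i(y_{i+1}-\beta^hy_i)$ over all bit strings. Hence $y_{i+1}-\beta^hy_i\to0$, and $\beta^h$ is Pisot by Lemma 2.3.

Let $\gamma\ne\rho$ be a conjugate of $\rho$. It is an eigenvalue of the $p$-th power of the adjacency matrix, so $|\gamma|<\rho$ by the choice of $p$. Then $\gamma^{h/p}$ is a conjugate of $\beta^h$ other than $\beta^h$, so $|\gamma|<1$. Thus $\rho$ is Pisot.

Conversely, suppose $\rho$ is Pisot and $E_Q$ is bounded. If $R=1$, then $E=E_Q$. Otherwise, let $Z(v)=(E(v0^{pj}))_{j<\deg R}$, and let $\Gamma$ be the companion matrix of $R$. Then $Z(v0^p)=\Gamma Z(v)+O(1)$. By (V3), it follows that $Z(vs)=\Gamma Z(v)+O(1)$ for every $s$ of length $p$. The spectral radius of $\Gamma$ is less than $1$, so $Z$ is bounded. ∎

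One can decide whether a given algebraic number is Pisot. One can also decide whether an integer rational series takes finitely many values [MS77, BR11]. This proves Theorem 1.5.

## 6 Morphic words

A word is *morphic* if it is a coding, that is, a letter-to-letter image, of an infinite fixed point generated by a morphism. It is *uniformly recurrent* if each of its factors occurs with bounded gaps. The structure $(\mathbb N;+,w)$ has one unary predicate for each letter of $w$.

Periodic words are automatic in base $2$. For the rest of this section, $w$ is uniformly recurrent, morphic and not periodic. We prove the following.

**Proposition 6.1.** *There is a regular numeration system $S_w$, with growth rate greater than $1$, such that $w$ is $S_w$-automatic and every $S_w$-recognizable relation is definable in $(\mathbb N;+,w)$.*

### 6.1 A hierarchy of return words

For $i\ge1$, let $\operatorname{lcp}(i)$ be the length of the longest common prefix of $w$ and $w_iw_{i+1}\cdots$. It is finite, as $w$ is not periodic. Put $\operatorname{lcp}(0)=\infty$. For $\ell\ge1$, let
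$$O_\ell=\{i:\operatorname{lcp}(i)\ge\ell\}=\{o_0<o_1<\cdots\}.$$
These notions are definable in $(\mathbb N;+,w)$.

The factors $w[o_j,o_{j+1})$ are the *return words* at $\ell$. Number them $1,2,\dots$ in order of first appearance. The sequence of these numbers, for $j=0,1,\dots$, is the *derived sequence* $D_\ell$.

By [Dur13], $w$ is a coding of a fixed point of a primitive substitution. The following results therefore apply.

**Fact 6.2 ([Dur98a, DHS99]).** *The set $\{D_\ell:\ell\ge1\}$ is finite. Moreover, there is an integer $K\ge2$ such that, for all $n\ge1$:*

1. *every factor of length $n$ occurs in every factor of length $Kn$;*
2. *distinct occurrences of a factor of length $n$ are at distance at least $n/K$.*

In particular, return words at $\ell$ have length between $\ell/K$ and $K\ell$.

Let $\ell^+$ be the least value of $\operatorname{lcp}$ on $O_{\ell+o_1}$, where $o_1$ is the least positive element of $O_\ell$. The map $\ell\mapsto\ell^+$ is definable, and $(1+1/K)\ell\le\ell^+\le K^2(K+1)\ell$. Moreover,
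$$O_{\ell^+}=O_{\ell+o_1}=\{o_j:D_\ell(j)=1\}.$$
Two return words at $\ell^+$ are equal exactly when the corresponding factors of $D_\ell$ are equal. Indeed, both words are followed by the prefix of length $\ell$, so the occurrences of that prefix inside them correspond. Thus $D_\ell$ determines $D_{\ell^+}$, and it determines how return words at $\ell^+$ split into return words at $\ell$.

By finiteness, there are an iterate $\Phi$ of $\ell\mapsto\ell^+$ and a value $\ell_0\ge1$ of $\operatorname{lcp}$ such that $D_{\Phi(\ell_0)}=D_{\ell_0}$. Replacing $\Phi$ by a power, we may assume $\Phi(\ell)\ge9K^4\ell$ for all $\ell$. Define the *levels* $\ell_n=\Phi^n(\ell_0)$, and put $\Lambda_n=O_{\ell_n}$. Every level is a value of $\operatorname{lcp}$.

All levels have the same derived sequence $D$. A single substitution $\sigma$ describes, for every $n$, how the return words at $\ell_{n+1}$ split into those at $\ell_n$. We have $\sigma(D)=D$, and $\sigma(1)$ begins with $1$.

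The substitution $\sigma$ is primitive. Indeed, a return word at $\ell_{n+1}$ has length at least $9K^3\ell_n$. By Fact 6.2(1), it contains every return word at $\ell_n$ followed by the prefix of length $\ell_n$.

Let $\lambda(j)$ be the length of the $j$-th return word at $\ell_0$, extended additively to words. Then
$$\Lambda_n=\{\lambda(\sigma^n(D[0,i))):i\ge0\}.\tag{3}$$

### 6.2 Defining the levels

The levels were obtained by iteration, so it is not yet clear that they are definable. The key step is to code sets of levels by integers. Let
$$\operatorname{Mark}(x)=\{\operatorname{lcp}(i)\ :\ 0<i\le x,\ \ 2K^3(x-i)<\operatorname{lcp}(i)\}.$$
This is a finite set, definable uniformly in $x$.

**Lemma 6.3.** *Every finite set of levels equals $\operatorname{Mark}(x)$ for some $x$.*

*Proof.* Let $m_1>\dots>m_s$ be levels. For each $j$, some factor of length $m_j+1$ agrees with the prefix of $w$ on exactly its first $m_j$ letters. By Fact 6.2(1), there is therefore $y_j>0$ with
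$$\operatorname{lcp}(y_j)=m_j,\qquad y_j+m_j+1\le2Km_j.$$
Put $x_0=0$, $x_j=x_{j-1}+y_j$, $x=x_s$ and $m_0=\infty$.

By induction, $\operatorname{lcp}(x_j)=m_j$. Indeed, from position $x_{j-1}$ on, $w$ repeats its own prefix for $m_{j-1}\ge y_j+m_j+1$ letters.

For $1\le j<s$ we have
$$x-x_j\le4Km_{j+1}\le\frac{4m_j}{9K^3}.$$
So $2K^3(x-x_j)<m_j$, which is also true for $j=s$. Hence every $m_j$ is in $\operatorname{Mark}(x)$.

Now let $x_{j-1}<i<x_j$ and $e=\operatorname{lcp}(i)$. Fact 6.2(2) gives
$$\min(e,m_{j-1})\le K(i-x_{j-1})<2K^2m_j.$$
Since $m_{j-1}>2K^2m_j$, this forces $e<2K^2m_j$. A second use of Fact 6.2(2) gives
$$x-i\ge x_j-i\ge\frac{\min(e,m_j)}K\ge\frac e{2K^3}.$$
So $i$ contributes nothing to $\operatorname{Mark}(x)$. ∎

It follows that $\ell$ is a level if and only if there is $x$ such that $\ell\in\operatorname{Mark}(x)$ and every element of $\operatorname{Mark}(x)$ is either $\ell_0$ or the image under $\Phi$ of another element. So the set of levels is definable. By Lemma 6.3, $(\mathbb N;+,w)$ interprets WS1S, with the levels as positions.

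*Proof of Proposition 6.1.* We use the Dumont–Thomas numeration [DT89] of $\sigma$, followed by one digit for the offset inside a return word.

Consider the words $d_{N-1}\dots d_0\,o$ that satisfy the following conditions. Start from $j_N=1$. For each $n<N$, require $d_n<|\sigma(j_{n+1})|$, and let $j_n$ be the letter of $\sigma(j_{n+1})$ at index $d_n$, counting from $0$. Finally, require $o<\lambda(j_0)$.

These words form a regular language. In lexicographic order, those of length $N+1$ enumerate the integers in $[0,\lambda(\sigma^N(1)))$. A leading zero does not change the integer, because $\sigma(1)$ begins with $1$. Removing leading zeros thus gives a regular numeration system $S_w$. Its growth rate is the Perron eigenvalue $\beta>1$ of $\sigma$.

The letter $w_x$ is determined by $j_0$ and $o$, so $w$ is $S_w$-automatic.

By (3), the digit $d_n$ of $x$ is the number of elements of $\Lambda_n$ in $(x',x]$, where $x'$ is the largest element of $\Lambda_{n+1}$ not exceeding $x$. This number is bounded by a constant, so it is definable from $x$ and $\ell_n$. The digit $o$ is the distance from $x$ down to $\Lambda_0$. Hence the map from numbers to their representations is definable. By Fact 2.1, so is every $S_w$-recognizable relation. ∎

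### 6.3 Proof of Theorem 1.6

Apply Theorem 1.5 to $S_w$. If addition is $S_w$-recognizable, then case (1) holds by Fact 2.1. Otherwise, Proposition 6.1 shows that multiplication is definable in $(\mathbb N;+,w)$. The two cases exclude each other.

For the last statement, let $w$ be a coding of the fixed point $u$ of a primitive substitution $\tau$ with Perron eigenvalue $\theta$. Suppose addition is $S_w$-recognizable, so that some power of $\beta$ is Pisot. We show that $\theta$ is Pisot. The first step follows Durand's argument for his version of Cobham's theorem [Dur98b].

Let $v$ be a non-empty prefix of $u$ that is followed by the letter $u_0$, and put $x_n=|\tau^n(v)|$. By the Perron–Frobenius theorem, $x_n/\theta^n$ has a positive limit, and
$$\operatorname{lcp}(x_n)\ge|\tau^n(u_0)|\ge c\,x_n$$
for some $c>0$.

For large $n$, let $m=m(n)$ be the largest index with $\ell_m\le c\,x_n$. Then $x_n\in\Lambda_m$ and $x_n=O(\ell_m)$. By (3), $x_n=\lambda(\sigma^m(D[0,i)))$ for some $i\ge1$ that is bounded independently of $n$.

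For each fixed $i\geq1$, the ratio $\lambda(\sigma^m(D[0,i)))/\beta^m$ has a positive limit as $m\to\infty$. So the sequence $n\log\theta$ has only finitely many limit points modulo $\log\beta$. Hence $\log\theta/\log\beta$ is rational, and some power $\theta^k$ is Pisot.

Every conjugate $\gamma\ne\theta$ of $\theta$ satisfies $|\gamma|<\theta$, by primitivity. So $\gamma^k$ is a conjugate of $\theta^k$ other than $\theta^k$, and $|\gamma|<1$. Thus $\theta$ is Pisot. ∎

**Example 6.4.** The substitution $a\mapsto abbb$, $b\mapsto a$ is primitive, with eigenvalues $(1\pm\sqrt{13})/2$. Both have modulus greater than $1$. Its fixed point $w=abbbaaaabbb\cdots$ has irrational letter frequencies, so it is not periodic. Hence $(\mathbb N;+,w)$ defines multiplication. ◁

## 7 Conclusion

For the bases, numeration systems and words studied here, the theory is decidable only when finite automata already decide it. Over the natural numbers there is no intermediate case: an unbounded shift error yields all of arithmetic.

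Three questions remain. First, our formulas use quantifier alternation, so we do not know for which non-Pisot bases the existential fragment is decidable. Second, Theorem 1.6 does not cover morphic words that are not uniformly recurrent. Third, the decidable systems are now identified one at a time, and it is natural to ask which infinite families of them admit a single decision procedure in the style of [KMS26].
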